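# Automatic comparison beyond amenability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every free minimal action of $\mathrm{SL}_n(\mathbb Z)$ on the Cantor set has dynamical comparison when $n\ge3$, and that this fails when $n=2$. The positive result holds for every countable group with an amenable subgroup that is linked to each of its conjugates. Examples include arithmetic groups of rational rank at least two, Thompson's groups, products of free groups, and all groups with an infinite amenable normal subgroup. In the other direction, every nonamenable free product of two nontrivial residually finite groups has a free minimal Cantor action without comparison.

## 1. Introduction

For an ergodic probability-measure-preserving action, a measurable set can be cut up and translated into any set of larger measure. Glasner and Weiss [GW95] proved a topological counterpart for minimal homeomorphisms of the Cantor set. If a clopen set $U$ is smaller than a clopen set $V$ for every invariant probability measure, then finitely many clopen pieces of $U$ can be moved disjointly into $V$. For general groups this property is called *dynamical comparison*. Since the work of Kerr [Ker20], it has been a basic problem to decide whether every free minimal action has it.

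For amenable groups the answer is affirmative. Downarowicz and Zhang [DZ23] treated groups of locally subexponential growth, Kerr and Naryshkin [KN25] treated elementary amenable groups, and Glasner and Liu [GL26] recently settled the general case. Comparison is also known for minimal *amenable actions* of many nonamenable groups [GGKN23], and Elek and Timár [ET26] have extended this to minimal amenable ample groupoids. On the other hand, Boldrini and Prasad [BP26] found topologically free minimal actions of $F_\infty$ without comparison.

Two questions are left by these results. Is there a nonamenable group all of whose free minimal Cantor actions have comparison? Can comparison fail for an action which is free and minimal, or for a finitely generated group? To our knowledge both were open. We answer both affirmatively, and show that the dividing line passes between $\mathrm{SL}_2(\mathbb Z)$ and $\mathrm{SL}_3(\mathbb Z)$.

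In Bell's work on selfless crossed products [Bel26], comparison is a hypothesis. Bell shows that, for strictly ergodic actions, comparison is equivalent to the existence of *balanced towers*. These are tall clopen towers on which prescribed functions have approximately prescribed averages. Their shapes need not be Følner sets, and height alone makes a bounded rounding error harmless. He also observes that comparison passes from a strictly ergodic subgroup action to a measure-preserving action of the whole group. We build similar towers along subgroups, which we also call balanced, and in place of the ergodic hypothesis we have a condition on the group alone.

We call a subgroup $H\le G$ *linked* if, for every $t\in G$, some infinite subgroup of $H$ is normalised by an infinite subgroup of $tHt^{-1}$.

**Theorem A.** *Let $G$ be a countable group with a linked amenable subgroup $H$. Then every free minimal action of $G$ on the Cantor set has dynamical comparison. It suffices that the action is minimal and that $H$ acts freely.*

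The action need not be amenable, and it may have any number of invariant measures. Theorem 6.1 gives a version without minimality. The hypothesis on the group is easy to check.

**Corollary B.** *Every free minimal Cantor action of each of the following countable groups has dynamical comparison:*

1. *groups with an infinite amenable normal or commensurated subgroup, and restricted wreath products $A\wr B$ with $A$ nontrivial and $B$ infinite;*
2. *direct products of two groups which each contain an infinite amenable subgroup;*
3. *finite-index subgroups of $\mathrm{SL}_n(R)$, where $n\ge3$ and $R$ is an infinite commutative integral domain;*
4. *arithmetic subgroups of connected semisimple $\mathbb Q$-groups of $\mathbb Q$-rank at least two;*
5. *groups of homeomorphisms of a nonempty metrisable space in which every nonempty open set supports a nontrivial element, such as Thompson's groups $F$, $T$ and $V$.*

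The proof of Theorem A has two parts. First, balanced towers along $H$ round a strictly positive real function to integer-valued functions. Linkedness makes the result independent, up to equidecomposition, of the conjugate of $H$ that is used. Real functions can then be transported by all of $G$, which gives comparison whenever the target set meets every $H$-orbit. Second, we move a small part of an arbitrary target so that it does meet every $H$-orbit. This requires sharing one clopen set among finitely many conjugates of $H$, and linkedness allows us to resolve their conflicts one pair at a time.

Passing between subgroups with infinite intersection is familiar from the theory of cost [Gab00]. Towers for an infinite normal subgroup also underlie Naryshkin's extension theorem for amenable groups [Nar24].

For free products, the sharing problem in the second part can be unsolvable.

**Theorem C.** *Let $A$ and $B$ be nontrivial countable residually finite groups, not both of order two. Then $A*B$ has a free minimal action on the Cantor set without dynamical comparison. In particular, this holds for $F_d$, $d\ge2$.*

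The obstruction is a continuous form of one found by Marks [Mar16] in Borel combinatorics. The new point is to realise it in a minimal action. The two theorems together give the following.

**Corollary D.** *For $n\ge2$, every free minimal Cantor action of $\mathrm{SL}_n(\mathbb Z)$ has dynamical comparison if and only if $n\ge3$.*

Theorem A also removes the comparison hypothesis from several known results. No exactness assumption is needed below.

**Corollary E.** *Let $G\curvearrowright X$ be a free minimal Cantor action of a countable group with a linked amenable subgroup.*

1. *If there is no invariant probability measure, then $C(X)\rtimes_\lambda G$ is simple and purely infinite.*
2. *If there is exactly one, then the action has balanced towers, and the canonical expectation has norm averaging in the sense of [Bel26].*
3. *The transformation groupoid satisfies Matui's AH conjecture.*

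Section 2 fixes notation, and Section 3 constructs balanced towers along a subgroup. Sections 4 and 5 contain the two parts of the argument described above. They are combined in Section 6, where Corollaries B and E are also proved. Section 7 treats free products.

## 2. Preliminaries

**Notation 2.1.** Until Section 7, $G$ is a countably infinite group acting on a nonempty compact metrisable zero-dimensional space $X$. Functions are real-valued, except in crossed products. We put $\mathbb Z_+=\{0,1,2,\dots\}$ and $(su)(x)=u(s^{-1}x)$.

For $K\le G$, let $M_K(X)$ be the compact set of $K$-invariant Borel probability measures. For $u,v\in C(X)$ we write
$$u<_Kv\quad\text{if}\quad \mu(u)<\mu(v)\ \text{ for every }\mu\in M_K(X).$$
This is vacuous when $M_K(X)$ is empty. By compactness, $u<_Kv$ implies $u+\varepsilon<_Kv$ for some $\varepsilon>0$. If $L\le K$, then $u<_Lv$ implies $u<_Kv$.

### 2.1. Subequivalence and comparison

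For $f,g\in C(X,\mathbb Z_+)$, write $f\precsim_Kg$ if there are a finite set $F\subseteq K$ and functions $f_s\in C(X,\mathbb Z_+)$ such that
$$f=\sum_{s\in F}f_s,\qquad \sum_{s\in F}sf_s\le g.$$
This relation respects addition, and it is transitive by Riesz decomposition. We abbreviate $\precsim_G$ to $\precsim$. For clopen sets, $1_U\precsim1_V$ is the usual dynamical subequivalence, written $U\prec V$.

**Definition 2.2.** The action has *dynamical comparison* if $U\prec V$ for all nonempty clopen sets $U,V$ with $1_U<_G1_V$.

**Theorem 2.3** (Glasner–Liu [GL26, Theorem A]). *Every action of a countably infinite amenable group $K$ on $X$ has dynamical comparison. Consequently, $f<_Kg$ implies $f\precsim_Kg$ for $f,g\in C(X,\mathbb Z_+)$.*

To obtain the second assertion from the first, take $m$ larger than $f$ and $g$, and let $K\times\mathbb Z/m$ act on $X\times\mathbb Z/m$. Compare the sets $\{(x,j):0\le j<f(x)\}$ and $\{(x,j):0\le j<g(x)\}$, and sum over $j$. For parts 3–5 of Corollary B, we only use Theorem 2.3 for nilpotent $K$, where it is due to Downarowicz and Zhang [DZ23].

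A function $g\in C(X,\mathbb Z_+)$ is *$K$-full* if finitely many $K$-translates of $\{g>0\}$ cover $X$. We use the same word for clopen sets. If $K$ is amenable and $0<_Kg$, then $g$ is $K$-full. Otherwise the complement of $K\{g>0\}$ would be a nonempty closed invariant set, and would carry an invariant measure.

### 2.2. Markers

The following lemma is standard.

**Lemma 2.4.** *Let $E\subseteq G$ be a finite symmetric set containing $e$, whose nontrivial elements have no fixed points. Every clopen set $C$ contains a clopen set $Y$ such that $C\subseteq EY$ and $sY\cap Y=\emptyset$ for all $s\in E\setminus\{e\}$.*

*Proof.* Partition $C$ into clopen sets $C_1,\dots,C_r$, each disjoint from its translates by $E\setminus\{e\}$. Put $Y_0=\emptyset$ and $Y_i=Y_{i-1}\cup(C_i\setminus EY_{i-1})$, and take $Y=Y_r$. ∎

We call $Y$ an *$E$-marker* in $C$. If $P^{-1}P\subseteq E$, then the sets $pY$, $p\in P$, are pairwise disjoint.

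## 3. Balanced towers along a subgroup

A *tower partition* is a finite family of pairs $(B_i,S_i)$, with $B_i\subseteq X$ clopen and $S_i\subseteq G$ finite, whose levels $sB_i$, $s\in S_i$, partition $X$. In [Bel26, Definition 3.1], tower averages are compared with an integral. Here we compare the tower averages of two functions, one of which is integer-valued.

**Proposition 3.1.** *Let $L\le G$ be an infinite subgroup acting freely, let $u\in C(X)$ be nonnegative, and let $\varepsilon>0$. There are a tower partition $\{(B_i,S_i)\}_i$ with $S_i\subseteq L$ and a function $f\in C(X,\mathbb Z_+)$ such that*
$$\Big|\frac1{|S_i|}\sum_{s\in S_i}f(sy)-\frac1{|S_i|}\sum_{s\in S_i}u(sy)\Big|<\varepsilon,\qquad y\in B_i. \tag{3.1}$$
*In particular, $|\mu(f)-\mu(u)|<\varepsilon$ for every $\mu\in M_L(X)$.*

*Proof.* By uniform approximation, we may assume that $u$ is locally constant. Choose a finite set $P\subseteq L$ with $e\in P$ and $|P|>1/\varepsilon$. Put $E=P^{-1}P$, and let $Y$ be an $E$-marker in $X$. Enumerate $E=\{s_1,\dots,s_m\}$, listing the elements of $P$ first, and set
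$$Y_j=\Big\{y\in Y:s_jy\notin\bigcup_{l<j}s_lY\Big\}.$$
The sets $s_jY_j$ partition $X$, and $Y_j=Y$ when $s_j\in P$.Partition $Y$ into clopen sets $B_i$ on which the set $S_i=\{s_j:y\in Y_j\}$ and the values $u(s_jy)$ do not depend on $y$. This gives a tower partition with $P\subseteq S_i$. Let $f$ vanish off $Y$, and put
$$f(y)=\Big\lfloor\sum_{s\in S_i}u(sy)\Big\rfloor,\qquad y\in B_i.$$
The two sums in (3.1) differ by less than one, which proves (3.1). Multiplying by $|S_i|$, integrating over $B_i$ and summing over $i$ gives the last assertion. ∎

**Corollary 3.2.** *With $L$ as above, let $u\in C(X)$ be strictly positive and let $\varepsilon>0$. There is $f\in C(X,\mathbb Z_+)$ with $u-\varepsilon<_Lf<_Lu$.*

*Proof.* Choose $0<\delta\le\varepsilon/2$ with $\delta\le\min u$. Apply Proposition 3.1 to $u-\delta$ with tolerance $\delta$. ∎

## 4. Transporting real functions

In this section and the next, $H\le G$ is a linked amenable subgroup which acts freely on $X$. Then $H$ is infinite, and its conjugates also act freely.

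For an infinite amenable subgroup $K\le G$ and a strictly positive $u\in C(X)$, define
$$\Lambda_K(u)=\{f\in C(X,\mathbb Z_+): f\precsim f'\text{ for some }f'\in C(X,\mathbb Z_+)\text{ with }f'<_Ku\}.$$
The subequivalence in this definition uses all of $G$. The set $\Lambda_K(u)$ is downward closed under $\precsim$, and it increases with $u$.

**Lemma 4.1.** *Let $u,v\in C(X)$ be strictly positive.*

1. *If $K\le G$ is amenable and $L\le K$ is infinite and acts freely, then $\Lambda_L(u)=\Lambda_K(u)$.*
2. *$\Lambda_H(tu)=\Lambda_H(u)$ for every $t\in G$.*
3. *$\Lambda_H(u+v)=\{f:f\precsim g+h\text{ for some }g\in\Lambda_H(u),\ h\in\Lambda_H(v)\}$.*

*Proof.* (1) Since $<_L$ implies $<_K$, we have $\Lambda_L(u)\subseteq\Lambda_K(u)$. Conversely, suppose that $f<_Ku$, and choose $\varepsilon>0$ with $f<_Ku-\varepsilon$. Corollary 3.2 gives $f'$ with $u-\varepsilon<_Lf'<_Lu$. Then $f<_Kf'$, so $f\precsim f'$ by Theorem 2.3. Hence $f\in\Lambda_L(u)$.

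(2) Choose infinite subgroups $L\le H$ and $L'\le tHt^{-1}$ such that $L'$ normalises $L$. The group $LL'$ is amenable, since it has the normal subgroup $L$ and $LL'/L$ is a quotient of $L'$. By (1),
$$\Lambda_H(tu)=\Lambda_L(tu)=\Lambda_{LL'}(tu)=\Lambda_{L'}(tu)=\Lambda_{tHt^{-1}}(tu).$$
The last set equals $\Lambda_H(u)$. Indeed, $f<_Hu$ is equivalent to $tf<_{tHt^{-1}}tu$, and $f\precsim tf\precsim f$.

(3) The inclusion $\supseteq$ follows by addition. If $f<_Hu+v$, choose $\varepsilon>0$ with $f<_Hu+v-2\varepsilon$. Corollary 3.2 gives $g,h$ with
$$u-\varepsilon<_Hg<_Hu,\qquad v-\varepsilon<_Hh<_Hv.$$
Then $f<_Hg+h$, so $f\precsim g+h$ by Theorem 2.3. ∎

The next proposition passes from $H$-invariant measures to $G$-invariant measures. The transport is carried out in small steps, so that every function involved stays strictly positive.

**Proposition 4.2.** *If $u,v\in C(X)$ are strictly positive and $u<_Gv$, then $\Lambda_H(u)\subseteq\Lambda_H(v)$.*

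*Proof.* Let $Z$ be the linear span of the functions $t\varphi-\varphi$, where $t\in G$ and $\varphi\in C(X)$. The affine space $v-u+Z$ meets the open cone of strictly positive functions. Otherwise Hahn–Banach would give a probability measure $\mu$ which vanishes on $Z$ and satisfies $\mu(v-u)\le0$, contrary to $u<_Gv$. Hence there is
$$c=\sum_{j=1}^r(t_j\varphi_j-\varphi_j)\quad\text{with}\quad c\le v-u.$$
After adding constants, we may assume that each $\varphi_j$ is strictly positive.

Choose an integer $m$ with $\frac1m\sum_j\varphi_j<\min\{u,v\}$ pointwise, and put $w_k=u+\frac km(v-u)$ for $0\le k\le m$. Then $w_k'=w_k-\frac1m\sum_j\varphi_j$ is strictly positive, and
$$w_k=w_k'+\sum_j\frac{\varphi_j}m,\qquad w_k+\frac cm=w_k'+\sum_j\frac{t_j\varphi_j}m.$$
By Lemma 4.1(3), the value of $\Lambda_H$ on a sum of strictly positive functions is determined by its values on the summands. Lemma 4.1(2) therefore gives, for $k<m$,
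$$\Lambda_H(w_k)=\Lambda_H(w_k+c/m)\subseteq\Lambda_H(w_{k+1}).$$
Since $w_0=u$ and $w_m=v$, the result follows. ∎

**Corollary 4.3.** *Let $f,g\in C(X,\mathbb Z_+)$. If $g$ is $H$-full and $f<_Gg$, then $f\precsim g$.*

*Proof.* For a suitable finite set $F\subseteq H$, the function $v=|F|^{-1}\sum_{s\in F}sg$ is strictly positive. It has the same integral as $g$ for every $H$-invariant measure. Choose $\varepsilon>0$ with $f+\varepsilon<_Gv$. By Proposition 4.2,
$$f\in\Lambda_H(f+\varepsilon)\subseteq\Lambda_H(v).$$
Thus $f\precsim f'$ for some $f'$ with $f'<_Hv$. Then $f'<_Hg$, and Theorem 2.3 gives $f'\precsim g$. ∎

## 5. Spreading a full set

Even in a minimal action, a nonempty clopen set may miss entire $H$-orbits. We now show that it can be rearranged to meet all of them. The first lemma finds a subset which is small along one subgroup but remains visible along another.

**Lemma 5.1.** *Let $L,L'\le G$ be infinite subgroups which each act freely, and suppose that $L'$ normalises $L$. For every clopen set $C$ and every $\delta>0$, there is a clopen set $Y\subseteq C$ such that*

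1. *$\nu(Y)<\delta$ for every $\nu\in M_{L'}(X)$;*
2. *$\mu(Y)>0$ for every $\mu\in M_L(X)$ with $\mu(C)\ge\delta$.*

*Proof.* Choose a finite set $P\subseteq L'$ with $|P|>1/\delta$, and put $E'=P^{-1}P$. Next choose a finite set $Q\subseteq L$ with $|Q|>|E'|/\delta$, and put
$$E=\bigcup_{s\in E'}s^{-1}Q^{-1}Qs.$$
Since $L'$ normalises $L$, we have $E\subseteq L$. Let $Y$ be an $(E\cup E')$-marker in $C$. The sets $pY$, $p\in P$, are disjoint, which gives (1).

For fixed $s\in E'$, the sets $qsY$, $q\in Q$, are also disjoint. Every $\mu\in M_L(X)$ therefore satisfies $\mu(sY)\le1/|Q|$, and so $\mu(E'Y)<\delta$. Now $C\subseteq EY\cup E'Y$. If $\mu(C)\ge\delta$, it follows that $\mu(EY)>0$. As $E\subseteq L$, this gives $\mu(Y)>0$. ∎

**Proposition 5.2.** *If $U\subseteq X$ is clopen and $G$-full, there is an $H$-full function $g\in C(X,\mathbb Z_+)$ with $g\precsim1_U$.*

*Proof.* Write $X=t_1U\cup\dots\cup t_rU$, and put
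$$H_i=t_i^{-1}Ht_i,\qquad \mathcal M_i=\{\mu\in M_{H_i}(X):\mu(U)\ge1/r\}.$$
Each $\mathcal M_i$ is compact. We construct pairwise disjoint clopen sets $U_i\subseteq U$ such that
$$\mu(U_i)>0\quad\text{for all }i\text{ and all }\mu\in\mathcal M_i. \tag{5.1}$$

Begin with $U_i=U$ for every $i$, and treat the pairs $i<j$ in turn. By compactness, there is $\delta>0$ such that the current sets satisfy $\mu(U_i)\ge\delta$ on $\mathcal M_i$ and $\nu(U_j)\ge\delta$ on $\mathcal M_j$. Apply linkedness to $t_it_j^{-1}$ and conjugate by $t_i^{-1}$. This gives an infinite subgroup $L\le H_i$ which is normalised by an infinite subgroup $L'\le H_j$.

Let $Y\subseteq U_i$ be given by Lemma 5.1. Replace $U_i$ by $Y$ and $U_j$ by $U_j\setminus Y$. These two sets are now disjoint, and (5.1) still holds. Later steps only shrink the sets, so they preserve disjointness.

Put $g=\sum_i1_{t_iU_i}$. Then $g\precsim1_U$. Given $\mu\in M_H(X)$, choose $i$ with $\mu(t_iU)\ge1/r$. The measure $C\mapsto\mu(t_iC)$ belongs to $\mathcal M_i$, so $\mu(t_iU_i)>0$. Hence $0<_Hg$, and $g$ is $H$-full. ∎

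## 6. Comparison and its consequences

### 6.1. The main theorem

**Theorem 6.1.** *Suppose that a linked amenable subgroup $H\le G$ acts freely on $X$. Let $f,g\in C(X,\mathbb Z_+)$. If $g$ is $G$-full and $f<_Gg$, then $f\precsim g$.*

*Proof.* Choose $\varepsilon>0$ with $f+\varepsilon<_Gg$, and a finite set $P\subseteq H$ with $|P|>1/\varepsilon$. Let $Y$ be a $P^{-1}P$-marker in $\{g>0\}$. Then $Y$ is $G$-full, and $\mu(Y)<\varepsilon$ for every $\mu\in M_G(X)$.

Proposition 5.2 gives an $H$-full function $g_0\precsim1_Y$. The function $g'=(g-1_Y)+g_0$ is $H$-full and satisfies $f<_Gg'$. By Corollary 4.3, $f\precsim g'\precsim g$. ∎

*Proof of Theorem A.* In a minimal action every nonempty clopen set is $G$-full. Apply Theorem 6.1 to indicator functions. ∎

### 6.2. Examples and applications

*Proof of Corollary B.* In each case we specify an amenable subgroup $H$. For $t\in G$, we then find infinite subgroups $L\le H$ and $L'\le tHt^{-1}$ which either coincide or commute.

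(1) Take the given normal or commensurated subgroup. For $A\wr B$, take $H=\bigoplus_B\langle a\rangle$, where $a\in A$ is nontrivial. In each case $L=L'=H\cap tHt^{-1}$ is infinite.

(2) Let $H_1$ and $H_2$ be infinite amenable subgroups of the two factors. Take $H=H_1\times H_2$, $L=H_1$ and $L'=tH_2t^{-1}$.

(3) Let $k$ be the fraction field of $R$, and fix a nonzero $v\in k^n$. Let $H$ be the abelian group of elements of $G$ of the form $1+v\otimes\varphi$ with $\varphi(v)=0$. Its conjugate $tHt^{-1}$ is the corresponding group for $tv$. Since $n\ge3$, some nonzero functional $\varphi$ vanishes on both $v$ and $tv$. The groups
$$\{1+\lambda\,v\otimes\varphi:\lambda\in k\},\qquad\{1+\lambda\,(tv)\otimes\varphi:\lambda\in k\}$$
commute. Clearing denominators shows that each meets $\mathrm{SL}_n(R)$, and hence $G$, in an infinite subgroup.

(4) Let $H$ be the intersection of $G$ with the unipotent radical of a minimal parabolic $\mathbb Q$-subgroup $\mathbf P$. We use standard facts about relative roots [Bor91, §§20–21]. The groups $\mathbf P$ and $t\mathbf Pt^{-1}$ contain a common maximal $\mathbb Q$-split torus, and determine two positive systems of roots for it. Every root subgroup meets $G$ in an infinite group.

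If the two positive systems share a root, use its root subgroup for both $L$ and $L'$. Otherwise they are opposite. Choose distinct simple roots $\alpha,\beta$ of the first system. No $i\alpha-j\beta$ with $i,j>0$ is a root, so the root subgroups of $\alpha$ and $-\beta$ commute. Intersect them with $G$.

(5) The space has no isolated points. Choose distinct points $z,z'$ and nontrivial elements $g_k,g_k'$ with pairwise disjoint supports, shrinking to $z$ and $z'$ respectively. They generate an abelian group $H$. Given $t$, one of $z,z'$ differs from $tz$. Let $L$ be generated by a tail of the sequence associated with that point, and let $L'$ be generated by a tail of $(tg_kt^{-1})_k$. Both groups are infinite. For sufficiently late tails their supports are disjoint. ∎

*Proof of Corollary E.* The action has comparison by Theorem A.

(1) We recall the standard argument. Let $\mathbb E$ be the canonical faithful expectation, and let $a\ge0$ satisfy $\|\mathbb E(a)\|=1$. Approximate $a$ within $1/4$ by a Fourier polynomial. By freeness, there is a nonempty clopen set $V$ on which $\mathbb E(a)>3/4$ and which is disjoint from its translates by the nontrivial group elements occurring in that polynomial. Then $1_Va1_V\ge\frac141_V$. Since $X\prec V$, there is an isometry $w$ with $w=1_Vw$. Thus $w^*aw$ is invertible, which gives simplicity and pure infiniteness.

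(2) By [Bel26, Sections 3 and 4], a strictly ergodic Cantor action with comparison has balanced towers and norm averaging.

(3) Li [Li25] proved the AH conjecture for every minimal ample groupoid $\mathcal G$ with comparison whose unit space is the Cantor set. That is, the sequence
$$H_0(\mathcal G)\otimes\mathbb Z/2\to[[\mathcal G]]_{\mathrm{ab}}\to H_1(\mathcal G)\to0$$
is exact, where $[[\mathcal G]]$ is the topological full group. ∎

## 7. Free products

Fix $A$ and $B$ as in Theorem C, and put $G=A*B$. We construct a free minimal action in which
$$\text{no two disjoint clopen sets meet, respectively, every }A\text{-orbit and every }B\text{-orbit.} \tag{M}$$
Marks [Mar16] proved the Borel analogue for the free part of a shift. We work with finite approximations. Lemma 7.1 is Erdős's high-girth argument [Erd59], and the marking step in Lemma 7.3 is a form of round elimination [BFH+16]; compare [BCG+24]. Minimality comes from combining these with the passage to critical systems in Lemma 7.2.

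### 7.1. Finite systems

A *system* $\mathcal S=(S,T,R)$ consists of a finite $A$-set $S$, a finite $B$-set $T$, and a set of *edges* $R\subseteq S\times T$. Its *elements* are the points of $S\sqcup T$, and the two ends of an edge are *neighbours*. Its *orbit graph* is the multigraph whose vertices are the orbits in $S$ and $T$, with one edge for each member of $R$. A *morphism* is a pair of equivariant maps carrying edges to edges. It is *deterministic* if any two neighbours of an element have the same image.

A *solution* is a set of elements which meets every orbit and contains no pair of neighbours. An unsolvable system is *critical* if deleting any nonempty family of orbits makes it solvable. Every unsolvable system has an edge and has a critical subsystem.

**Lemma 7.1.** *Let $\mathcal S$ be unsolvable, let $A'\trianglelefteq A$ and $B'\trianglelefteq B$ have finite index, and let $\ell\ge1$. There is an unsolvable system $\mathcal S'\to\mathcal S$ whose point stabilisers lie in $A'$ or $B'$, and whose orbit graph has no cycle of length at most $\ell$.*

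*Proof.* First replace $S$ by $S\times A/A'$ and $T$ by $T\times B/B'$, taking all pairs over $R$ as edges. The image of a solution would be a solution of $\mathcal S$. We may therefore assume that the stabiliser condition already holds.

Let $m$ be the largest size of an orbit, and put $\theta=1/(2\ell)$. Consider $S\times[N]$ and $T\times[N]$, with trivial action on $[N]$. Keep each pair over $R$ independently with probability $N^{\theta-1}$. The expected number of cycles of length at most $\ell$ in the orbit graph is $O(N^{1/2})$.

Let $(s,t)\in R$, and let $I,J\subseteq[N]$ have size at least $N/m$. The number of edges between $\{s\}\times I$ and $\{t\}\times J$ has mean at least $N^{1+\theta}/m^2$. For large $N$, Chernoff's inequality bounds the probability that it is at most $N$ by $\exp(-cN^{1+\theta})$, with $c>0$ independent of $N$. There are at most $|R|4^N$ choices of $(s,t),I,J$.

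Hence, for large $N$, some outcome has at most $N$ short cycles and more than $N$ edges between each such pair of sets. Delete one edge from each short cycle to obtain $\mathcal S'$.

Suppose that $O'$ is a solution of $\mathcal S'$. Let $O$ consist of the elements $z$ such that $(z,i)\in O'$ for at least $N/m$ indices $i$. By the pigeonhole principle, $O$ meets every orbit. Neighbours in $O$ would give neighbours in $O'$. Thus $O$ solves $\mathcal S$, a contradiction. ∎

A *tree over $\mathcal S$* is a system with a morphism to $\mathcal S$, whose orbit graph is a tree and in which each element lies in at most one edge. Elements lying in no edge are *exits*. Two trees with exits over neighbours can be joined by adding an edge.

**Lemma 7.2.** *Let $\mathcal S$ be critical. Then every element has a neighbour. Moreover, let $O$ be a set of elements containing no pair of neighbours, and let $\omega$ be an orbit. Then some tree over $\mathcal S$ contains a copy of $\omega$ and has no exit over $O$.*

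*Proof.* Call an element $z$ *closable* if some tree has an exit over $z$ and no other exit over $O$. Let $O^*$ be the set of elements of $O$ which have no closable neighbour.

If the orbit of $z$ misses $O^*$, then $z$ is closable. Indeed, take a copy of that orbit. To each of its elements in $O\setminus\{z\}$, join a tree witnessing that one of its neighbours is closable. It follows that every neighbour of an element of $O^*$ lies in an orbit which meets $O^*$.

Suppose that $O^*\ne\emptyset$, and delete all orbits meeting $O^*$. By criticality, the remaining system has a solution $O'$. There is no edge between $O^*$ and $O'$, so $O^*\cup O'$ solves $\mathcal S$. This is a contradiction.

Every element of $O$ therefore has a closable neighbour. Taking $O$ to be a singleton proves the first assertion. For the second, take a copy of $\omega$ and join a witnessing tree to each of its elements in $O$. ∎

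**Lemma 7.3.** *Let $\mathcal S$ be critical and let $\omega$ be an orbit. There is an unsolvable system $\mathcal S'$ with a deterministic morphism to $\mathcal S$, obtained from a disjoint union of trees by adding edges between exits, such that each of these trees contains a copy of $\omega$.*

*Proof.* Fix $R_1\subseteq R$. Say that an edge $(s,t)$ is *owned* by $s$ if it belongs to $R_1$, and by $t$ otherwise. Let $O$ be the set of elements which own all their edges. It contains no pair of neighbours.

By Lemma 7.2, there is a tree $\mathcal T(R_1)$ containing a copy of $\omega$ with no exit over $O$. *Mark* each exit, lying over $z$ say, with an edge of $\mathcal S$ which contains $z$ but is not owned by $z$.

Let $\mathcal S'=(S',T',R')$ be the disjoint union of these trees over all $R_1\subseteq R$, with the following additional edges. Join an exit in $S'$ to an exit in $T'$ whenever they have the same mark. The natural map to $\mathcal S$ is a deterministic morphism. Indeed, a non-exit has just one neighbour, and all neighbours of an exit lie over the other end of its mark.

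Suppose that $O'$ is a solution of $\mathcal S'$. A tree with $m$ orbits contains at least $m$ elements of $O'$, while each of its $m-1$ edges contains at most one. Hence every tree has an exit in $O'$.

Let $R_1$ be the set of marks of exits in $O'\cap S'$. Choose an exit $z\in O'$ of $\mathcal T(R_1)$, with mark $\rho$. If $z\in S'$, then $\rho\in R_1$, so $\rho$ is owned by the image of $z$. This contradicts the choice of marks. If $z\in T'$, then the choice of marks gives $\rho\in R_1$. So $\rho$ is also the mark of an exit in $O'\cap S'$, and that exit is a neighbour of $z$. This is again a contradiction. ∎

### 7.2. The limit action

*Proof of Theorem C.* Choose decreasing sequences $(A_k)_{k\ge0}$ and $(B_k)_{k\ge0}$ of finite-index normal subgroups of $A$ and $B$, each with trivial intersection. We may arrange that $p=[A:A_0]$ and $q=[B:B_0]$ satisfy $1/p+1/q<1$.

*Step 1: construction.* Let $\mathcal S_0$ consist of $A/A_0$ and $B/B_0$, with every pair an edge. It is unsolvable. Given $\mathcal S_{k-1}$, perform the following operations.

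1. Apply Lemma 7.1 with $A_k$, $B_k$ and $\ell=k$.
2. For each orbit $\omega\subseteq S_{k-1}$ in turn, pass to a critical subsystem. If it has an orbit over $\omega$, apply Lemma 7.3 to one such orbit.
3. Pass to a critical subsystem, and call it $\mathcal S_k$.

Lemma 7.3 is applied at least once, so the composite $\mathcal S_k\to\mathcal S_{k-1}$ is deterministic.

Let $X=\varprojlim R_k$, which is nonempty. Every element of $\mathcal S_k$ has a neighbour, so by compactness the projections from $X$ to $\varprojlim S_k$ and $\varprojlim T_k$ are surjective. They are injective by determinism. Through these two homeomorphisms, $A$ and $B$ act on $X$, and hence so does $G$.

In every system occurring in the construction, a point $x\in X$ determines an edge $(\sigma(x),\tau(x))$. The map $\sigma$ is $A$-equivariant and the map $\tau$ is $B$-equivariant.

*Step 2: freeness.* The stabiliser condition shows that $A$ and $B$ act freely. An element not conjugate into either factor is conjugate to a word $g=a_nb_n\cdots a_1b_1$ with nontrivial $a_i\in A$ and $b_i\in B$. Choose $k\ge2n$ with $a_i\notin A_k$ and $b_i\notin B_k$ for all $i$. Consider the system produced by operation (1) at stage $k$.

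If $gx=x$, the edges determined by $x,b_1x,a_1b_1x,\dots$ form a closed walk of length $2n$ in its orbit graph. Consecutive edges are distinct, because the letters of $g$ have no fixed points in this system. The walk therefore contains a cycle of length at most $k$, which is impossible.

*Step 3: minimality.* The cylinders given by elements of the sets $S_{k-1}$ form a base for $X$. Fix a nonempty cylinder, given by an element of an orbit $\omega\subseteq S_{k-1}$. Since the cylinder is nonempty, Lemma 7.3 was applied to an orbit over $\omega$. Let $\mathcal S'$ be the resulting system.

For $x\in X$, consider the elements of $\mathcal S'$ which occur as coordinates of points of $Gx$. They form a nonempty union of orbits. If this union contains a non-exit, it contains the unique neighbour of that element. It therefore contains a whole tree, and hence an orbit over $\omega$. Thus $Gx$ meets the cylinder.

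The action is minimal. Since it is also free and $G$ is infinite, $X$ has no isolated points, and so is a Cantor set.

*Step 4: property (M).* Suppose that $C,D\subseteq X$ are disjoint clopen sets, where $C$ meets every $A$-orbit and $D$ meets every $B$-orbit. For some $k$, they are the preimages of sets $C_k\subseteq S_k$ and $D_k\subseteq T_k$. For $l\ge k$, let $O_l$ be the preimage of $C_k\sqcup D_k$ in $\mathcal S_l$.

The edges with both ends in $O_l$ form an inverse system of finite sets. Its limit is empty, because $C\cap D=\emptyset$. The elements whose orbit misses $O_l$ likewise form an inverse system with empty limit. Both finite sets are therefore empty for large $l$. Then $O_l$ solves $\mathcal S_l$, a contradiction.

*Step 5: failure of comparison.* Let $U$ and $V$ be the cylinders of the identity cosets in $A/A_0$ and $B/B_0$. The sets $U$ and $X\setminus V$ are nonempty, and every $\mu\in M_G(X)$ satisfies
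$$\mu(U)=1/p<1-1/q=\mu(X\setminus V).$$

Suppose that $U\prec X\setminus V$, so that $1_U=\sum_sf_s$ and $\sum_ssf_s\le1-1_V$. Telescoping along a word for each $s$ gives
$$\sum_ssf_s=1_U+c_A+c_B.$$
Here $c_A$ is a finite sum of functions $a\varphi-\varphi$ with $a\in A$ and $\varphi\in C(X,\mathbb Z)$, and $c_B$ is a similar sum for $B$. The continuous integer-valued functions
$$\alpha=1_U+c_A,\qquad\beta=1_V+c_B$$
satisfy $\alpha+\beta\le1$. Hence the clopen sets $C=\{\alpha\ge1\}$ and $D=\{\beta\ge1\}$ are disjoint.

The closure of any $A$-orbit is an inverse limit of finite transitive $A$-sets. It therefore carries an $A$-invariant probability measure $\mu$, and $\mu(\alpha)=1/p>0$. So the open set $C$ meets every $A$-orbit. In the same way, $D$ meets every $B$-orbit. This contradicts (M). ∎

*Proof of Corollary D.* For $n\ge3$, apply Corollary B(3). The group $\mathrm{SL}_2(\mathbb Z)$ contains $F_2$ with finite index. Induce the action $F_2\curvearrowright X$ of Theorem C to $\mathrm{SL}_2(\mathbb Z)$. The resulting action, on finitely many copies of $X$, is free and minimal.

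Any element carrying a point of the original copy into that copy belongs to $F_2$. Every invariant probability measure restricts there to a nonzero $F_2$-invariant measure. The same two clopen sets therefore violate comparison. ∎

**Remark 7.4.** Freeness of the $H$-action cannot be omitted from Theorem A. The group $F_2\times\mathbb Z$ has a linked amenable subgroup, but it acts minimally without comparison through its first factor.

**Remark 7.5.** The construction above does not control the invariant measures. It therefore does not decide whether a strictly ergodic action of a finitely generated group can fail comparison [Bel26, Question 2].

Theorems A and C do not cover all groups. Two natural cases remain.

**Question 1.** Does every acylindrically hyperbolic group have a free minimal Cantor action without comparison?

**Question 2.** Does every free minimal Cantor action of a cocompact lattice in $\mathrm{SL}_3(\mathbb R)$ have comparison?
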